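\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{facts}[theorem]{Facts}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb{Z})}
\newcommand{\GL}{\mathrm{GL}(2,\mathbb{Z})}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[II$_1$ Factors and Non-commutative Tori]
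{Classification of II$_1$ Factors\\ Associated with Non-commutative Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The twisted group factors $L_\alpha(\Gamma)$ of $\Z^2\rtimes\Gamma$, with $\alpha$
irrational and $\Gamma\subseteq\SL$ non-amenable, are completely classified up to
isomorphism and amplification. For $\Gamma=\SL$, two of them are isomorphic if and
only if $\beta\equiv\pm\alpha$ mod $\Z$, and stably isomorphic if and only if
$\beta\in\GL\cdot\alpha$. The fundamental group is trivial unless $\alpha$ is
quadratic, in which case it is the group of positive units of a real quadratic
order. We also answer a question of Ueda: his HNN extensions $M_\alpha$ and
$M_\beta$ are isomorphic if and only if $\beta\equiv\pm\alpha$ mod $\Z$.
\end{abstract}

\section{Introduction}

The irrational rotation $C^*$-algebra $A_\alpha$ remembers its angle. By the work
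of Pimsner--Voiculescu \cite{PV} and Rieffel \cite{Ri1}, $A_\alpha\cong A_\beta$ if
and only if $\beta\equiv\pm\alpha$ mod $\Z$, and the two algebras are Morita
equivalent if and only if $\alpha$ and $\beta$ lie in one orbit of $\GL$. None of
this survives the weak closure, since the factor $R_\alpha$ generated in the trace
representation is always the AFD type II$_1$ factor. One may ask whether the angle
reappears when $R_\alpha$ is used to build a non-amenable factor.

This question arose for two families. The first was introduced by Ueda
\cite[\S6.1]{Ue} as an example of his HNN extensions of von Neumann algebras. It
consists of the full factors $M_\alpha$ obtained from $R_\alpha$ by adjoining a
stable unitary that conjugates one canonical generator to the other. Ueda asked in
\cite[\S6.1.4]{Ue} whether $M_\alpha$ depends on $\alpha$. The second family consists
of the crossed products
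\[
L_\alpha(\Gamma):=R_\alpha\rtimes\Gamma,\qquad \Gamma\subseteq\SL\ \text{non-amenable},
\]
that is, the twisted group factors of $\Z^2\rtimes\Gamma$. For free $\Gamma$ these
are HNN extensions too, with the whole of $R_\alpha$ amalgamated. They go back to
Popa \cite{Po1}, and Nicoara, Popa and Sasyk \cite{NPS} proved that, for fixed
$\Gamma$, they are mutually non-isomorphic \emph{modulo countable sets}. That proof is
a separability argument and does not distinguish any given pair of irrational
angles. To our knowledge the isomorphism problem has remained open for both
families.

We solve both problems. The main result (Theorem \ref{thm:main}) says that
\emph{$L_\beta(\Gamma')$ is isomorphic to the amplification $L_\alpha(\Gamma)^t$ if
and only if there are two matrices $h$ and
$\left[\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right]$ in $\GL$, of the same
determinant, such that}
\begin{equation}\label{eq:main}
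\Gamma'=h^{-1}\Gamma h,\qquad \beta=\frac{a\alpha+b}{c\alpha+d},\qquad t=|c\alpha+d|.
\end{equation}
Thus the factor remembers the angle and also the matrix group. For $\Gamma=\SL$ the
classification is exactly that of the $C^*$-algebras $A_\alpha$, and the fundamental
group detects real multiplication. For example, the fundamental group of
$L_{\sqrt2}(\SL)$ is $(1+\sqrt2)^{\Z}$, while that of $L_\pi(\SL)$ is trivial. For
Ueda's factors we prove (Theorem \ref{thm:hnn}) that \emph{$M_\alpha\cong M_\beta$ if
and only if $\beta\equiv\pm\alpha$ mod $\Z$}.

Twisted group factors that remember their cocycles are known for other classes of
groups; see Donvil--Vaes \cite{DV} for wreath products and the recent preprint
\cite{OA} for lattices with property (T). Twisted group factors with property (T) and
non-trivial fundamental group appear in \cite{FT}. The difficulty in our case is the
following. Popa's theory \cite{Po1} locates $R_\alpha$ inside $L_\alpha(\Gamma)$, but it
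leaves us with two actions on the AFD factor that agree only up to inner
automorphisms. For free $\Gamma$ the perturbing cocycle is subject to no constraint,
and we know nothing about its regularity. What has to be recovered from these data
is the dual action of the $2$-torus, modulo inner automorphisms.

The article is arranged as follows. Notation and known results are collected in
\S2. In \S3 we study the $R_\alpha$-$R_\beta$ bimodules that are compatible with the
dual actions, which we call linear. We give a criterion for linearity and derive the
arithmetic relation in \eqref{eq:main} from it. The isomorphisms in \eqref{eq:main}
come from the Heisenberg modules of Connes \cite{Co} and Rieffel \cite{Ri1}, made
equivariant by the metaplectic representation; for the use of such modules in
$C^*$-crossed products by cyclic groups see \cite{BCHL}. The heart of the article is
\S4, where we prove that an irreducible bimodule which is equivariant under a
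non-amenable group of matrices is linear. We do this by showing that the Fourier
expansions of certain unitaries have bounded width. If not, we rescale at the
critical width and obtain in an ultraproduct a non-trivial cocycle, which the dynamics
on three lines in the plane forces to be trivial. Controlling Fourier expansions of
a group of unitaries is in the spirit of the height technique of Ioana--Popa--Vaes
\cite{IPV}, and the use of directions of frequencies goes back to Burger \cite{Bu} and
Ozawa \cite{Oz}. The factors $L_\alpha(\Gamma)$ are classified in \S5. In \S6 we treat
$M_\alpha$. There the group of matrices is replaced by a pair of Cartan subalgebras,
each known up to inner conjugacy. Neshveyev and St{\o}rmer \cite{NS} obtained rigidity
from similar data for weakly mixing actions.

\section{Preliminaries on Non-commutative Tori and Bimodules}

Throughout, $\alpha$ and $\beta$ are irrational real numbers. We write
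\[
\e(t):=e^{2\pi\sqrt{-1}\,t},\qquad x\wedge y:=x_1y_2-x_2y_1\quad(x,y\in\R^2),\qquad
\Lambda_\alpha:=\Z+\alpha\Z,
\]
and $\Lambda_\alpha^2:=\Lambda_\alpha\times\Lambda_\alpha\subseteq\R^2$. The type II$_1$
factor $R_\alpha$ has an orthonormal basis of unitaries $W_x$, $x\in\Z^2$, with
\[
W_xW_y=\e\left(\tfrac{\alpha}{2}\,x\wedge y\right)W_{x+y}.
\]
Its canonical generators are $u_\alpha:=W_{(1,0)}$ and $v_\alpha:=W_{(0,1)}$. The groups
$\R^2/\Z^2$ and $\SL$ act on $R_\alpha$ by
\[
\gamma_z(W_x):=\e(z\wedge x)W_x,\qquad \sigma_g(W_x):=W_{gx}.
\]
We have $\sigma_g\gamma_z=\gamma_{gz}\sigma_g$ and $\Ad W_x=\gamma_{\alpha x}$. The same
letters $W,\gamma,\sigma$ are used for $R_\beta$.

\begin{lemma}\label{lem:outer}
The automorphism $\gamma_z\sigma_g$ of $R_\alpha$ is inner if and only if $g=1$ and
$z\in\Lambda_\alpha^2$.
\end{lemma}
\begin{proof}
Suppose that $\gamma_z\sigma_g=\Ad w$. The moduli of the Fourier coefficients of $w$ are
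invariant under translation by $gx-x$ for each $x$, so $g=1$. Comparing coefficients
again shows that $z\in\alpha n+\Z^2$ for every $n$ in the support of $w$. The converse is
clear.
\end{proof}

Hence $L_\alpha(\Gamma):=R_\alpha\rtimes_\sigma\Gamma$ is a type II$_1$ factor in which
$R_\alpha$ has trivial relative commutant. Its canonical unitaries are denoted by
$u_g$, $g\in\Gamma$.

For a von Neumann algebra $P$ put $P^{(n)}:=M_n(\C)\otimes P$. Automorphisms and
conditional expectations are applied entrywise to matrices. Let $P_1,P_2$ be type
II$_1$ factors. A $P_1$-$P_2$ bimodule is \emph{bifinite} if its left and right
dimensions are finite. It is an \emph{equivalence bimodule} if, in addition, their
product is $1$; this means that each action is the commutant of the other. We have
$P_2\cong P_1^t$ if and only if there is an equivalence bimodule of left dimension $t$.
Every bimodule of finite left dimension has the form
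\[
\cH(\theta):=\left(M_{1,n}(\C)\otimes L^2(P_1)\right)p,\qquad x\cdot\xi\cdot y:=x\xi\theta(y),
\]
for a unital normal $*$-homomorphism $\theta:P_2\to pP_1^{(n)}p$. It is irreducible if and
only if $\theta(P_2)$ has trivial relative commutant, and we then call $\theta$
irreducible.

A unitary $U$ on a bimodule \emph{implements} a pair of automorphisms
$(\vartheta_1,\vartheta_2)$ if $U(x\xi y)=\vartheta_1(x)U(\xi)\vartheta_2(y)$. On an
irreducible bimodule $U$ is unique up to a scalar. On $\cH(\theta)$ such a $U$ exists if
and only if there is a unitary $v\in P_1^{(n)}$ with
$\Ad v\circ\vartheta_1\circ\theta=\theta\circ\vartheta_2$.

\begin{facts}\label{facts:popa}\
\begin{itemize}
\item[(A)] {\rm(\cite[Theorem 2.1, Corollary 2.3]{Po2})} Let $N\subseteq P$ and
$B\subseteq pP^{(n)}p$ be tracial von Neumann algebras, and let $B$ be generated by a
group $\mathcal G$ of unitaries. The following are equivalent, and are denoted by
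$B\preceq_PN$.
\begin{itemize}
\item There are a normal $*$-homomorphism $\phi:B\to N^{(m)}$ and a non-zero partial
isometry $w\in p\left(M_{n,m}(\C)\otimes P\right)\phi(1)$ with $bw=w\phi(b)$ for all $b\in B$.
\item No sequence $b_j\in\mathcal G$ satisfies $\|E_N(y^*b_jy')\|_2\to0$ for all
$y,y'\in P^{(n)}$.
\end{itemize}
\item[(B)] {\rm(\cite[Theorem A.1]{Po1})} Let $D$ be a Cartan subalgebra of a type
{\rm II}$_1$ factor $P$, and let $B$ be one of $pP^{(n)}p$. If $B\preceq_PD$, then
$w^*Bw=(\C^n\otimes D)q$ for a projection $q\in\C^n\otimes D$ and a partial isometry
$w\in P^{(n)}$ with $ww^*=p$.
\item[(C)] {\rm(\cite{Po1}, \cite{NPS})} Let $\Gamma,\Gamma'\subseteq\SL$ be non-amenable.
Every equivalence $L_\alpha(\Gamma)$-$L_\beta(\Gamma')$ bimodule contains a non-zero
$R_\alpha$-$R_\beta$ sub-bimodule of finite left dimension, and one of finite right
dimension.
\end{itemize}
\end{facts}

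Let us recall why (C) holds. Let $\Phi:L_\beta(\Gamma')\to pL_\alpha(\Gamma)^{(n)}p$ be an
isomorphism. Since $\Gamma$ has the Haagerup property, there are positive definite
functions in $c_0(\Gamma)$ that tend to $1$ pointwise. The pair
$(\Z^2\rtimes\Gamma',\Z^2)$ has the relative property (T) \cite{Bu}, and the twist
disappears in conjugation representations. So the corresponding multipliers of
$L_\alpha(\Gamma)^{(n)}$ tend to the identity uniformly on the $\Phi(W_x)$. By (A) we get
$\Phi(R_\beta)\preceq R_\alpha$, which is the first assertion. The second is symmetric.

A \emph{Weyl system with constant $\kappa\in\R$} is a strongly continuous family of
unitaries $V_z$, $z\in\R^2$, such that
$V_zV_w=\e\left(\frac{\kappa}{2}z\wedge w\right)V_{z+w}$.

\begin{facts}\label{facts:weyl}\
\begin{itemize}
\item[(A)] {\rm(\cite{Ba}, \cite{Fo})} Every continuous projective unitary representation
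of $\R^2$ is given by a Weyl system. If $\kappa\neq0$, this is a multiple of the unique
irreducible Weyl system $\pi_\kappa$ with constant $\kappa$.
\item[(B)] {\rm(\cite{Ri2})} Let $r>0$, and let $\kappa r^2$ be irrational. Then
$\pi_\kappa(r\Z^2)''$ is a type {\rm II}$_1$ factor, and the Hilbert space of $\pi_\kappa$
has dimension $|\kappa|r^2$ over it.
\item[(C)] {\rm(\cite{Fo})} There is a unitary representation $U$ of $\SL$ with
$U_g\pi_\kappa(z)U_g^*=\pi_\kappa(gz)$.
\end{itemize}
\end{facts}

In (C), the metaplectic representation is a priori projective. Its phases can be
normalized because $\SL=\langle g_1,g_2:g_1^4=1,\ g_1^2=g_2^3\rangle$.

\section{Linear Bimodules: Characterization and Construction}

\begin{definition}{\rm{\bf(Linear bimodules)}}
An irreducible $R_\alpha$-$R_\beta$ bimodule is linear, with matrix $L\in M_2(\R)$, if it
carries a Weyl system $V$ such that $V_z$ implements $(\gamma_z,\gamma_{Lz})$ for every
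$z\in\R^2$.
\end{definition}

\begin{definition}{\rm{\bf(The uniformity condition)}}
A unital normal $*$-homomorphism $\theta:R_\beta\to pR_\alpha^{(n)}p$ satisfies the
condition {\rm(U)} if
\[
\lim_{z\to0}\ \inf_{x\in\Z^2}\left|\tau\big(\theta(W_x)^*\gamma_z(\theta(W_x))\big)\right|=\tau(p).
\]
\end{definition}

In words, the $\theta(W_x)$ are almost eigenvectors of $\gamma_z$ for small $z$, uniformly
in $x$.

\begin{proposition}\label{prop:linear}
If $\theta$ is irreducible and satisfies {\rm(U)}, then $\cH(\theta)$ is linear.
\end{proposition}
\begin{proof}
For $z\in\R^2$ consider the unitary representation
\[
\xi\longmapsto\gamma_z(\theta(W_x))\,\xi\,\theta(W_x)^*
\]
of $\Z^2$ on $\gamma_z(p)L^2(R_\alpha^{(n)})p$. The spectral measure of the vector
$\gamma_z(p)p$ has total mass at most $\tau(p)$. By (U), the moduli of its Fourier
coefficients tend to $\tau(p)$ uniformly as $z\to0$. By Wiener's lemma it has an atom
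$\chi(z)\in\R^2/\Z^2$ whose mass tends to $\tau(p)$. The corresponding component $\eta_z$ of
$\gamma_z(p)p$ satisfies $\|\eta_z-p\|_2\to0$ and
\begin{equation}\label{eq:eigen}
\gamma_z(\theta(y))\,\eta_z=\eta_z\,\theta(\gamma_{\chi(z)}(y)),\qquad y\in R_\beta.
\end{equation}
Since $\theta$ is irreducible, $\eta_z$ is a positive multiple of a partial isometry $w_z$
with $w_z^*w_z=p$ and $w_zw_z^*=\gamma_z(p)$. We have $\|w_z-p\|_2\to0$, and then
\eqref{eq:eigen} shows that $\chi(z)\to0$.

For small $z,z'$, the vectors $\gamma_z(w_{z'})w_z$ and $w_{z+z'}$ are both close to $p$, so
they are not orthogonal. They are eigenvectors of the same representation, with
eigenvalues $\chi(z)+\chi(z')$ and $\chi(z+z')$. So $\chi$ is a continuous local
homomorphism, and $\chi(z)=Lz$ near $0$ for a real matrix $L$. For small $z$ the unitary
$\xi\mapsto\gamma_z(\xi)w_z$ of $\cH(\theta)$ implements $(\gamma_z,\gamma_{Lz})$, and it tends
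strongly to $1$ as $z\to0$. Taking products, we see that every $(\gamma_z,\gamma_{Lz})$ is
implemented. By irreducibility we obtain a projective representation of $\R^2$ that is
continuous at $0$, and Facts \ref{facts:weyl} (A) applies.
\end{proof}

\begin{lemma}\label{lem:matrix}
Let $\cH$ be a bifinite linear bimodule with matrix $L$. Then $L$ is invertible. If a
pair $(\sigma_g,\sigma_{g'})$ is implemented on $\cH$, then $g'=LgL^{-1}$.
\end{lemma}
\begin{proof}
A unitary implementing $(\gamma_z,\id)$ lies in the commutant of the right action, which
is a type II$_1$ factor with separable predual. It is an eigenvector of the $\Ad W_x$
with eigenvalue $\e(-z\wedge x)$. Hence $(\gamma_z,\id)$ is implemented for only countably
many $z$, and the same holds for $(\id,\gamma_z)$. The first statement shows that
$\mathrm{Ker}\,L$ is countable, hence zero. If $U$ implements $(\sigma_g,\sigma_{g'})$, then
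$V_{gz}^*UV_zU^*$ implements $(\id,\gamma_{(g'L-Lg)z})$. So $g'L-Lg$ has countable range
and is zero.
\end{proof}

\begin{theorem}\label{thm:arith}
Let $\cH$ be a linear equivalence $R_\alpha$-$R_\beta$ bimodule with matrix $L$ and left
dimension $t$. Then
\[
L^{-1}=th\quad\text{with }h\in\GL,\qquad t\Lambda_\beta=\Lambda_\alpha.
\]
The integers $a,b,c,d$ defined by $t\beta=a\alpha+b$ and $t=c\alpha+d$ satisfy
$ad-bc=\det h$. If $t=1$, there is a unit vector $\xi\in\cH$ with
$\xi W_x\in\T\,W_{(\det h)hx}\,\xi$ for all $x\in\Z^2$.
\end{theorem}
\begin{proof}
Let $\kappa$ be the constant of $V$. Let $\lambda_n$ be left multiplication by $W_n$, and
let $\rho_n$ be right multiplication by $W_n^*$. These unitaries implement
$(\gamma_{\alpha n},\id)$ and $(\id,\gamma_{\beta n})$, respectively. Since $\cH$ is an
equivalence bimodule, $\gamma_z$ is inner on $R_\alpha$ if and only if $\gamma_{Lz}$ is inner
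on $R_\beta$. So $L\Lambda_\alpha^2=\Lambda_\beta^2$ by Lemma \ref{lem:outer}.

For $z\in\Lambda_\alpha^2$ write $z=m+\alpha n$ and $Lz=m'+\beta n'$ with
$m,n,m',n'\in\Z^2$. By irreducibility,
\begin{equation}\label{eq:Vz}
V_z\in\T\,\lambda_n\rho_{n'}.
\end{equation}
Conjugating by $V_w$ gives $\e(\kappa\,w\wedge z)=\e(w\wedge n-Lw\wedge n')$ for all
$w\in\R^2$. This means that
\begin{equation}\label{eq:kappa}
\kappa z=n-(\det L)L^{-1}n'.
\end{equation}
Take $Lz=m'\in\Z^2$, so that $n'=0$ and $\kappa L^{-1}m'=n$. If $\kappa\neq0$, then
$\kappa L^{-1}$ is an integer matrix. If $\kappa=0$, then $n=0$, and $L^{-1}$ itself is an
integer matrix. In either case $L^{-1}=sh$, where $s>0$ and $h$ is an integer matrix
whose entries have no common divisor. Write $h=h_1\,\mathrm{diag}[1,j]\,h_2$ with
$h_1,h_2\in\GL$ and $j\in\Z$. Then $sh\Lambda_\beta^2=\Lambda_\alpha^2$ gives
$s\Lambda_\beta=\Lambda_\alpha=sj\Lambda_\beta$. Hence $j=\pm1$ and $h\in\GL$.

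Write $s\beta=a\alpha+b$ and $s=c\alpha+d$. Taking $Lz=m'$ in \eqref{eq:kappa} gives
$\kappa s=c$. Taking $Lz=\beta n'$ gives $\kappa s\beta=a-s^{-1}\det h$. Therefore
\begin{equation}\label{eq:det}
\det h=s(a-c\beta)=ad-bc.
\end{equation}
It remains to prove that $s=t$, together with the last assertion.

Suppose first that $c\neq0$. Then $V$ is a multiple of $\pi_\kappa$, say with multiplicity
$k$. The elements $W_{cx}$, $x\in\Z^2$, generate subfactors of index $c^2$ in $R_\alpha$ and
in $R_\beta$. By \eqref{eq:Vz}, $V(s\Z^2)$ generates the left action of the first
subfactor. By \eqref{eq:Vz} and the formula $s^{-1}=\pm(a-c\beta)$, $V(\Z^2)$ generates the
right action of the second. Facts \ref{facts:weyl} (B) now gives
\[
c^2t=k|\kappa|s^2,\qquad c^2t^{-1}=k|\kappa|,
\]
so $t=s$. This number is irrational, and in particular it is not $1$.

Suppose next that $c=0$. Then $s=1$, $\kappa=0$, and $V_m$ is a scalar for $m\in\Z^2$. After
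multiplication by a character, $V$ is a representation of $\R^2/\Z^2$. It therefore has a
unit eigenvector $\xi$. The $W_x\xi$ are eigenvectors with distinct eigenvalues, and so are
the $\xi W_x$. Thus $\xi$ is a trace vector for both actions, and both dimensions are at
least $1$. Their product is $1$, so $t=1$ and the $W_x\xi$ form an orthonormal basis. The
last assertion follows by comparing eigenvalues, since
$Lw\wedge x=w\wedge(\det h)hx$.
\end{proof}

All the numerical data in Theorem \ref{thm:arith} do occur, and they occur equivariantly.

\begin{proposition}\label{prop:constr}
Let $\Gamma\subseteq\SL$ be a subgroup. Let $h$ and
$A=\left[\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right]$ be elements of $\GL$ with
$\det h=\det A$, and put $\beta:=(a\alpha+b)/(c\alpha+d)$. Then
$L_\beta(h^{-1}\Gamma h)\cong L_\alpha(\Gamma)^{|c\alpha+d|}$.
\end{proposition}
\begin{proof}
The quantity $|c\alpha+d|$ is a multiplicative cocycle for the action of $\GL$. So the
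isomorphisms in question can be composed and inverted, and it suffices to treat three
cases.

(1) $A=\mathrm{diag}[\det h,1]$. The map $W_x\mapsto W_{hx}$ is an isomorphism of $R_\beta$
onto $R_\alpha$ that carries $\sigma_{h^{-1}gh}$ to $\sigma_g$.

(2) $h=1$ and $\beta=\alpha+1$. Put $\epsilon(x):=x_1+x_2+x_1x_2$ mod $2$. This function
vanishes exactly on $2\Z^2$, so it is $\SL$-invariant. Moreover
$\epsilon(x+y)\equiv\epsilon(x)+\epsilon(y)+x\wedge y$. Hence
$W_x\mapsto(-1)^{\epsilon(x)}W_x$ is an equivariant isomorphism of $R_\beta$ onto $R_\alpha$.

(3) $h=1$, $\alpha>0$ and $\beta=-1/\alpha$. The Hilbert space $\cH$ of $\pi_1$ is an
$R_\alpha$-$R_\beta$ bimodule under
\[
W_x\,\xi\,W_y:=\pi_1(\alpha^{1/2}x)\,\pi_1(\alpha^{-1/2}y)\,\xi.
\]
By Facts \ref{facts:weyl}, its dimensions are $\alpha$ and $1/\alpha$, and $U_g$ implements
$(\sigma_g,\sigma_g)$. Define actions on $\cH\otimes\ell^2(\Gamma)$ by
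\[
xu_g(\xi\otimes\delta_k):=xU_g\xi\otimes\delta_{gk},\qquad
(\xi\otimes\delta_k)yu_g:=\xi\sigma_k(y)\otimes\delta_{kg}.
\]
The two actions commute, and each is induced from the corresponding action on $\cH$. So we
obtain an $L_\alpha(\Gamma)$-$L_\beta(\Gamma)$ bimodule of dimensions $\alpha$ and $1/\alpha$.
\end{proof}

\section{Ultraproducts and Rigidity}

We fix a free ultrafilter $\omega$ on $\mathbb N$. We begin with a lemma on frequencies
that will be applied to three different torus actions.

Let $(\cQ,\tau)$ be a tracial von Neumann algebra with a continuous $\tau$-preserving
action $\delta$ of $\R^2/\Z^2$. A vector $\xi\in L^2(\cQ)$ has \emph{frequency} $y\in\Z^2$ if
$\delta_z\xi=\e(z\wedge y)\xi$ for all $z$. Frequencies add under multiplication. Let $F_r$
be the projection onto the span of the vectors of frequency $|y|\le r$. An automorphism of
$\cQ$ has \emph{type} $g\in\SL$ if it has the form $\Ad v\circ\varsigma$, where $v\in\cQ$ is
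a unitary and $\varsigma$ is a $\tau$-preserving automorphism with
$\varsigma\delta_z=\delta_{gz}\varsigma$. Such a $\varsigma$ takes frequency $y$ to
frequency $gy$.

Fix a sequence $r_k\ge1$. Let $\cN_0$ be the $*$-algebra of bounded sequences $(b_k)$ in
$\cQ$ for which there is a constant $C$ with $F_{Cr_k}b_k=b_k$ for all $k$. Let
$\cN\subseteq\cQ^\omega$ be the von Neumann algebra generated by its image. Let $e$ be the
Jones projection of $\cN\subseteq\cQ^\omega$, and let $\Tr$ be the canonical trace on
$\langle\cQ^\omega,e\rangle$. As usual, we view $L^2(\cQ^\omega)$ inside the Hilbert space
ultraproduct $L^2(\cQ)^\omega$.

\begin{lemma}\label{lem:direction}\
\begin{itemize}
\item[(i)] For $b=(b_k)\in\cQ^\omega$ we have
\[
\|b-E_\cN(b)\|_2=\lim_{C\to\infty}\lim_{k\to\omega}\|(1-F_{Cr_k})b_k\|_2.
\]
In particular $\cQ\subseteq\cN$, and an automorphism that has a type leaves $\cN$ globally
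invariant.
\item[(ii)] Let $\mathcal S$ be a set of automorphisms of $\cQ$ whose types generate a
non-amenable group. Let $q\in\langle\cQ^\omega,e\rangle$ be positive with $\Tr(q)<\infty$.
If $q$ commutes with the unitaries of $L^2(\cQ^\omega)$ induced by $\mathcal S$, then
$q=eqe$. In particular, every $\mathcal S$-fixed element of $\cQ^\omega$ lies in $\cN$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $\cK\subseteq L^2(\cQ)^\omega$ be the closed subspace of all $(\xi_k)$ such that
$\lim_\omega\|F_{Cr_k}\xi_k\|=0$ for every $C$. Averaging $\delta$ against the Fej\'er kernel
of order $\lceil Cr_k\rceil$ in the $k$th coordinate defines a unital completely positive
map $T_C:\cQ^\omega\to\cN$. It is a Fourier multiplier with non-negative symbol, and the
symbol is at least $1/4$ on $|y|\le Cr_k/2$. If $\xi\in L^2(\cQ^\omega)\ominus L^2(\cN)$, then
$\langle T_C\xi,\xi\rangle=0$ for all $C$, and hence $\xi\in\cK$. On the other hand, the
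double limit in (i) vanishes on $\cN_0$, and so on $L^2(\cN)$. These two facts give the
formula.

(ii) For $\varphi\in C(\mathbb P^1(\R))$, let $\Pi(\varphi)$ multiply the component of
frequency $y\neq0$ by $\varphi(\R y)$. This defines a unital representation of
$C(\mathbb P^1(\R))$ on $\cK$. Let $b$ denote left or right multiplication by an element of
$\cN_0$; it preserves $\cK$. It changes frequencies by $O(r_k)$, while the vectors of $\cK$
have frequencies much larger than $r_k$. Hence $\Pi(\varphi_1)b\,\Pi(\varphi_2)=0$ whenever
$\varphi_1$ and $\varphi_2$ have disjoint supports.

It follows that $b$ commutes with $\Pi$. Indeed, let $\varphi$ be real, and let $E_j$ be the
spectral projection of $\Pi(\varphi)$ for $[j\varepsilon,(j+1)\varepsilon)$. Then $E_ibE_j=0$
for $|i-j|\ge2$, so $\|[\Pi(\varphi),b]\|\le4\varepsilon\|b\|$ for every $\varepsilon>0$.

Let $\Psi(\varphi)$ be the compression of $\Pi(\varphi)$ to
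$L^2(\cQ^\omega)\ominus L^2(\cN)$, extended by $0$ on $L^2(\cN)$. Then $\Psi$ is a positive map
with $\Psi(1)=1-e$. Each $\Psi(\varphi)$ commutes with the left and right actions of
$\cN_0$, and hence with those of $\cN$. In particular
$\Psi(\varphi)\in\langle\cQ^\omega,e\rangle$. Since $\cQ\subseteq\cN$, inner automorphisms of
$\cQ$ have no effect on $\Psi$. So the unitary induced by an automorphism of type $g$
conjugates $\Psi(\varphi)$ to $\Psi(\varphi\circ g^{-1})$. That unitary also preserves $\Tr$.
Therefore
\[
\varphi\longmapsto\Tr\big(q^{1/2}\Psi(\varphi)q^{1/2}\big)
\]
is a finite measure on $\mathbb P^1(\R)$ that is invariant under a non-amenable subgroup of
$\SL$. Such a subgroup contains two hyperbolic elements without common fixed point, so the
measure is zero. Thus $(1-e)q=0$. For the last assertion take $q=beb^*$, where $b$ is the
fixed element.
\end{proof}

We can now prove the rigidity theorem on which the classification rests.

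\begin{theorem}\label{thm:rigid}
Let $\theta:R_\beta\to pR_\alpha^{(n)}p$ be irreducible. Let $\Omega\subseteq\SL\times\SL$ be
a non-amenable subgroup on which both coordinate projections have finite kernel. Suppose
that $(\sigma_g,\sigma_{g'})$ is implemented on $\cH(\theta)$ for every $(g,g')\in\Omega$. Then
$\theta$ satisfies {\rm(U)}, and hence $\cH(\theta)$ is linear.
\end{theorem}
\begin{proof}
Put $Q:=R_\alpha^{(n)}$. To remove the phases in (U), we pass to
\[
\cQ:=Q\,\bar\otimes\,\overline Q,\qquad \delta_z:=\gamma_z\otimes\overline{\gamma_z},\qquad
\tilde p:=p\otimes\bar p,\qquad a_x:=\theta(W_x)\otimes\overline{\theta(W_x)},
\]
where $\overline Q$ is the conjugate algebra. Then $x\mapsto a_x$ is a representation of $\Z^2$
by unitaries of $\tilde p\cQ\tilde p$. The subalgebra
$\cR:=\theta(R_\beta)\,\bar\otimes\,\overline{\theta(R_\beta)}$ has trivial relative commutant in
$\tilde p\cQ\tilde p$. Each $a_x$ commutes, up to scalars, with its generators
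$\theta(W_y)\otimes\overline{\theta(W_{y'})}$.

For $\g=(g,g')\in\Omega$ choose a unitary $v\in Q$ with
$\Ad v\circ\sigma_g\circ\theta=\theta\circ\sigma_{g'}$, and put
\[
\vartheta_\g:=(\Ad v\circ\sigma_g)\otimes\overline{(\Ad v\circ\sigma_g)}.
\]
This automorphism has type $g$, and $\vartheta_\g(a_x)=a_{g'x}$. We use the same symbol for
its extension to $\cQ^\omega$.

\medskip\noindent
{\bf Claim.} \emph{Let $\Omega_0\subseteq\Omega$ have finite index. If
$b\in\tilde p\cQ^\omega\tilde p$ commutes with $\cR$ and is fixed by $\vartheta_\g$ for all
$\g\in\Omega_0$, then $b\in\C\tilde p$.}

\smallskip
The automorphism $\vartheta_\g$ also has type $g$ for each of the actions $\gamma\otimes\id$ and
$\id\otimes\overline\gamma$. Apply Lemma \ref{lem:direction} to these two actions with
$r_k=1$. It shows that $b$ can be approximated in $\|\cdot\|_2$ by sequences whose
frequencies for both actions stay in a fixed finite set. The joint eigenspaces of the two
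actions are finite dimensional, so $b\in\cQ$. The Claim follows because $\cR$ has trivial
relative commutant.

\medskip
From now on, frequencies refer to $\delta$. Let $\nu_x(y)$ be the squared norm of the
component of $a_x$ of frequency $y$, divided by $\tau(\tilde p)$. Then $\nu_x$ is a
probability measure on $\Z^2$, and
\[
\sum_y\nu_x(y)\,\e(z\wedge y)
=\tau(p)^{-2}\left|\tau\big(\theta(W_x)^*\gamma_z(\theta(W_x))\big)\right|^2.
\]
So (U) follows once we know that the family $\{\nu_x\}_{x\in\Z^2}$ is tight.

Suppose that it is not. Then there is $0<\varepsilon<1/4$ such that
$\sup_x\nu_x(|y|>r)>\varepsilon$ for all $r$. Let $r_k$ be the least positive integer with
\begin{equation}\label{eq:rk}
\max_{|x|\le k}\nu_x(|y|>r_k)\le\varepsilon.
\end{equation}
Then $r_k\to\infty$. By minimality, for all large $k$ there is $x_k^\circ\in\Z^2$ with
\begin{equation}\label{eq:xcirc}
|x_k^\circ|\le k,\qquad\nu_{x_k^\circ}(|y|\ge r_k)>\varepsilon.
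\end{equation}
Let $\cN$ and $e$ be defined by this sequence $(r_k)$. Let $X$ be the group of sequences
$x=(x_k)$ in $\Z^2$ with $\sup_k|x_k|/k<\infty$. For $x\in X$ put
\[
a_x:=(a_{x_k})\in\cQ^\omega,\qquad [x]:=\lim_{k\to\omega}x_k/k\in\R^2.
\]
The map $x\mapsto[x]$ is a surjective homomorphism. Let $X^\flat$ be the set of all $x\in X$
such that $|x_k|\le k$ for $\omega$-almost all $k$. Finally, fix $\g_0=(g_0,g_0')\in\Omega$
with $g_0'$ hyperbolic. By the assumption on the kernels, $g_0$ has infinite order.

\medskip\noindent
{\bf Step 1.} \emph{We have $\|a_x-E_\cN(a_x)\|_2^2\le4\varepsilon\tau(\tilde p)$ for all
$x\in X$.}

\smallskip
For $x\in X^\flat$, the bound $\varepsilon\tau(\tilde p)$ follows from \eqref{eq:rk} and Lemma
\ref{lem:direction} (i). The same bound then holds on $g'X^\flat$ for each $(g,g')\in\Omega$,
because $\vartheta_\g$ preserves $\cN$.

Given $x\in X$, write $x_k=\xi_k^++\xi_k^-$ along the expanding and the contracting
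eigenline of $g_0'$. Choose $j$ so large that $|(g_0')^{\mp j}\xi_k^\pm|\le k/2$ for all $k$.
Let $x_k^\pm$ be a lattice point nearest to $(g_0')^{\mp j}\xi_k^\pm$. Then $x^\pm\in X^\flat$,
and
\[
x=(g_0')^jx^++(g_0')^{-j}x^-+x^0
\]
with a bounded sequence $x^0$. Since $a_{x^0}\in\cQ\subseteq\cN$, the triangle inequality
gives the assertion.

\medskip\noindent
{\bf Step 2.} \emph{We have $a_x\in\cN$ for all $x\in X$.}

\smallskip
Let $q$ be the element of least norm in the closed convex hull of
$\{a_xea_x^*:x\in X\}$ in $L^2(\langle\cQ^\omega,e\rangle,\Tr)$. Then $0\le q\le\tilde p$ and
$\Tr(q)<\infty$. By Step 1,
\[
\Tr(qe)\ge\inf_{x\in X}\|E_\cN(a_x)\|_2^2\ge(1-4\varepsilon)\tau(\tilde p)>0.
\]
By uniqueness, $q$ commutes with each $a_x$ and with the unitaries induced by the
$\vartheta_\g$. It also commutes with $\cR$, because each $a_xea_x^*$ does. By Lemma
\ref{lem:direction} (ii) we have $q=eqe$, so $q=be$ with $0\neq b\in\tilde p\cN\tilde p$. The
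Claim shows that $b\in\C\tilde p$. Hence every $a_x$ commutes with $e$, which means that
$a_x\in\cN$.

\medskip\noindent
{\bf Step 3.} \emph{The rescaled torus action.}

\smallskip
Step 2 implies the uniform estimate
\begin{equation}\label{eq:tight}
\lim_{C\to\infty}\ \lim_{k\to\omega}\ \max_{|x|\le k}\nu_x(|y|>Cr_k)=0.
\end{equation}
Indeed, otherwise there are $\varepsilon'>0$, numbers $C_k$ tending to infinity along
$\omega$, and $x\in X^\flat$, such that $\nu_{x_k}(|y|>C_kr_k)>\varepsilon'$ for
$\omega$-almost all $k$. Then $a_x\notin\cN$ by Lemma \ref{lem:direction} (i).

For $\zeta\in\R^2$ define an automorphism of $\cQ^\omega$ by
$\psi_\zeta((b_k)):=(\delta_{\zeta/r_k}(b_k))$. This is an action of $\R^2$. It fixes $\cQ$
pointwise, because $r_k\to\infty$. In particular it fixes the unitaries $v\otimes\bar v$, so
\begin{equation}\label{eq:cov}
\vartheta_\g\psi_\zeta=\psi_{g\zeta}\vartheta_\g,\qquad\g=(g,g')\in\Omega.
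\end{equation}
Thus the unknown perturbations $v$ have disappeared from the commutation relation.

By Step 2, the images of the measures $\nu_{x_k}$ under $y\mapsto y/r_k$ converge along
$\omega$ to a probability measure $\mu_x$ on $\R^2$. Put
$c(\zeta,x):=a_x^*\psi_\zeta(a_x)$, a unitary of $\tilde p\cQ^\omega\tilde p$. Then
\begin{equation}\label{eq:fourier}
\tau(c(\zeta,x))=\tau(\tilde p)\int\e(\zeta\wedge\eta)\,d\mu_x(\eta)\ \ge\ 0.
\end{equation}
The positivity comes from the tensor form of $a_x$. By \eqref{eq:cov},
\begin{equation}\label{eq:equiv}
\vartheta_\g(c(\zeta,x))=c(g\zeta,g'x),\qquad\mu_{g'x}=g_*\mu_x.
\end{equation}
The family $\{\mu_x:x\in X^\flat\}$ is tight by \eqref{eq:tight}. By \eqref{eq:xcirc}, the
measure $\mu_{x^\circ}$ is not the point mass at $0$, so $c$ is not identically
$\tilde p$. We shall contradict this.

\medskip\noindent
{\bf Step 4.} \emph{There are three distinct lines $m_1,m_2,m_3$ and three distinct lines
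$\ell_1,\ell_2,\ell_3$ through $0$ such that $\psi_\zeta(a_x)=a_x$ whenever $\zeta\in m_i$ and
$[x]\in\ell_i$.}

\smallskip
Let $\ell_1$ be the contracting eigenline of $g_0'$. The matrix $g_0$ is hyperbolic or
parabolic. So there is a line $m_1$ such that $|g_0^j\eta|\to\infty$ as $j\to\infty$ for all
$\eta\notin m_1$. If $[x]\in\ell_1$, then $(g_0')^jx\in X^\flat$ for all large $j$. By
\eqref{eq:equiv} the measures $(g_0^j)_*\mu_x$, $j\ge0$, are then tight, which forces
$\mu_x(m_1)=1$. By \eqref{eq:fourier} we get $\psi_\zeta(a_x)=a_x$ for $\zeta\in m_1$.

By \eqref{eq:equiv}, every pair $(gm_1,g'\ell_1)$ with $(g,g')\in\Omega$ has the same
property. The stabilizers of $m_1$ and of $\ell_1$ in $\Omega$ are amenable, so they have
infinite index. By B.~H.~Neumann's lemma \cite{Ne}, finitely many of their cosets cannot
cover $\Omega$. This provides the other two pairs.

\medskip\noindent
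{\bf Step 5.} \emph{The map $c$ is multiplicative in each variable, and its values commute
with each other.}

\smallskip
Let $\mathcal Z$ be the algebra of all elements of $\tilde p\cQ^\omega\tilde p$ that are fixed
by every $\psi_\zeta$ and commute with every $a_x$. Put $X_i:=\{x\in X:[x]\in\ell_i\}$, so that
$X=X_1+X_2$. Let $x_1\in X_1$ and $\zeta_2\in m_2$. Choose $x_2\in X_2$ and $\zeta_1\in m_1$ with
$x_1+x_2\in X_3$ and $\zeta_1+\zeta_2\in m_3$. By Step 4,
\[
a_{x_1}a_{x_2}=\psi_{\zeta_1+\zeta_2}(a_{x_1}a_{x_2})=\psi_{\zeta_2}(a_{x_1})\,\psi_{\zeta_1}(a_{x_2}).
\]
Therefore
\[
c(\zeta_2,x_1)=a_{x_1}^*\psi_{\zeta_2}(a_{x_1})=a_{x_2}\psi_{\zeta_1}(a_{x_2})^*.
\]
The middle expression is fixed by $\psi_\zeta$ for $\zeta\in m_1$. It commutes with $a_{x'}$
for $x'\in X_2$, since $a_{x'}=\psi_{\zeta_2}(a_{x'})$. In the same way, the last expression is
fixed by $\psi_\zeta$ for $\zeta\in m_2$, and it commutes with $a_{x'}$ for $x'\in X_1$. Hence
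$c(\zeta_2,x_1)\in\mathcal Z$. By symmetry, $c(\zeta_1,x_2)\in\mathcal Z$ for all
$\zeta_1\in m_1$ and $x_2\in X_2$.

Now use the cocycle identities
\[
c(\zeta+\zeta',x)=c(\zeta,x)\,\psi_\zeta(c(\zeta',x)),\qquad
c(\zeta,x+x')=a_{x'}^*c(\zeta,x)a_{x'}\,c(\zeta,x').
\]
They show first that all values of $c$ lie in $\mathcal Z$, and then that $c$ is
multiplicative in each variable. An element of $\mathcal Z$ commutes with $a_x$ and with
$\psi_\zeta(a_x)$, so the values of $c$ commute.

\medskip\noindent
{\bf Step 6.} \emph{The contradiction.}

\smallskip
If $[x]=0$, then $x\in X_1\cap X_2$, so $c(\,\cdot\,,x)=\tilde p$. Thus we may regard $c$ as a
map on $\R^2\times\R^2$. By \eqref{eq:fourier} and tightness,
$\|c(\zeta,x)-\tilde p\|_2\to0$ as $\zeta\to0$, uniformly for $|x|<1$. Since
$c(\zeta,x/j)=c(\zeta/j,x)$ for integers $j\geq1$, the map $c$ is continuous in each variable.
Hence $c(s\zeta,x)=c(\zeta,sx)$ for all real $s$.

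So $c$ factors through $\R^2\otimes_\R\R^2$. It is trivial on the three-dimensional subspace
spanned by the $m_i\otimes\ell_i$. Let $\varrho$ be a non-zero bilinear form vanishing on that
subspace. It is unique up to a scalar, and it is non-degenerate. We obtain
\[
c(\zeta,x)=w(\varrho(\zeta,x))
\]
for a one-parameter unitary group $w$ in $\tilde p\cQ^\omega\tilde p$. By Step 3, $w$ is not
trivial.

Let $\g=(g,g')\in\Omega$. If $\varrho(\zeta,x)=0$, then \eqref{eq:equiv} gives
$w(s\varrho(g\zeta,g'x))=\tilde p$ for all $s$, and so $\varrho(g\zeta,g'x)=0$. Hence
$\varrho(g\,\cdot\,,g'\,\cdot\,)=\lambda(\g)\varrho$ for a scalar $\lambda(\g)$. Taking
determinants gives $\lambda(\g)=\pm1$. Thus $\Omega_0:=\mathrm{Ker}\,\lambda$ has index at most
$2$, and $\vartheta_\g$ fixes every $w(s)$ for $\g\in\Omega_0$.

The unitaries $a_x$ and $\psi_\zeta(a_x)$ induce the same automorphism of $\cR$, because
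$\psi_\zeta$ fixes $\cR$. So $w(s)$ commutes with $\cR$. By the Claim, $w(s)\in\T\tilde p$.
Since $\tau(w(s))\ge0$ by \eqref{eq:fourier}, we get $w(s)=\tilde p$ for all $s$. This is the
desired contradiction. Hence (U) holds, and $\cH(\theta)$ is linear by Proposition
\ref{prop:linear}.
\end{proof}

\section{Classification of the Crossed Products}

\begin{proposition}\label{prop:reduce}
Let $\Gamma,\Gamma'\subseteq\SL$ be non-amenable, and let $\cL$ be an equivalence
$L_\alpha(\Gamma)$-$L_\beta(\Gamma')$ bimodule. Then $\cL$ contains a linear equivalence
$R_\alpha$-$R_\beta$ bimodule $\cH$ with the same left dimension. Its matrix $L$ satisfies
$\Gamma'=L\Gamma L^{-1}$.
\end{proposition}
\begin{proof}
By Facts \ref{facts:popa} (C), $\cL$ has non-zero $R_\alpha$-$R_\beta$ sub-bimodules $\cL_1$ of
finite left dimension and $\cL_2$ of finite right dimension. The translates
$u_g\cL_1u_{g'}$ span $\cL$, so one of them is not orthogonal to $\cL_2$. Hence $\cL$ contains a
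non-zero bifinite $R_\alpha$-$R_\beta$ bimodule, and therefore an irreducible bifinite one,
$\cH$. Let
\[
\Omega:=\left\{(g,g')\in\Gamma\times\Gamma':(\sigma_g,\sigma_{g'})\text{ is implemented on }\cH\right\}.
\]
Thus $(g,g')\in\Omega$ if and only if $u_g\cH\cong\cH u_{g'}$ as bimodules.

Since $R_\alpha'\cap L_\alpha(\Gamma)=\C1$, the space $\cL$ is irreducible as an
$R_\alpha$-$L_\beta(\Gamma')$ bimodule. So the subspaces $\cH u_{g'}$, $g'\in\Gamma'$, span $\cL$.
Each $u_g\cH$ is therefore isomorphic to one of them, which shows that $\Omega$ projects onto
$\Gamma$. By symmetry it projects onto $\Gamma'$.

Let $P$ be the commutant of the right action on $\cH$. It is a type II$_1$ factor containing
$R_\alpha$ with finite index. The unitaries implementing the pairs $(\sigma_g,\id)$ lie in $P$.
By Lemma \ref{lem:outer} they are orthonormal over $R_\alpha$, so there are only finitely
many such $g$. The same argument applies on the other side. Hence both projections of
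$\Omega$ have finite kernel.

Theorem \ref{thm:rigid} now shows that $\cH$ is linear. By Lemma \ref{lem:matrix},
$g'=LgL^{-1}$ for all $(g,g')\in\Omega$. Thus $\Gamma'=L\Gamma L^{-1}$, and both kernels are in
fact trivial. The irreducible bimodules $\cH u_{g'}$ are then mutually non-isomorphic, and
hence mutually orthogonal. So $\cL=\bigoplus_{g'}\cH u_{g'}$ is induced from $\cH$ as a right
module, and $\cL$ and $\cH$ have the same right dimension. In the same way they have the
same left dimension. In particular $\cH$ is an equivalence bimodule.
\end{proof}

Combining this with the results of \S3, we obtain the main result.

\begin{theorem}\label{thm:main}
Let $\alpha,\beta$ be irrational, let $\Gamma,\Gamma'\subseteq\SL$ be non-amenable subgroups,
and let $t>0$. Then $L_\beta(\Gamma')\cong L_\alpha(\Gamma)^t$ if and only if there are $h$ and
$\left[\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right]$ in $\GL$ such that
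\[
\det h=ad-bc,\qquad\Gamma'=h^{-1}\Gamma h,\qquad\beta=\frac{a\alpha+b}{c\alpha+d},\qquad
t=|c\alpha+d|.
\]
\end{theorem}
\begin{proof}
Necessity follows from Proposition \ref{prop:reduce} and Theorem \ref{thm:arith}.
Sufficiency is Proposition \ref{prop:constr}.
\end{proof}

For the full modular group the invariants take the following form. We write $\mathcal F$ for
the fundamental group.

\begin{corollary}\label{cor:SL}
Put $L_\alpha:=L_\alpha(\SL)$.
\begin{itemize}
\item[(i)] $L_\alpha\cong L_\beta$ if and only if $\beta\equiv\pm\alpha$ mod $\Z$.
\item[(ii)] $L_\alpha$ and $L_\beta$ are stably isomorphic if and only if
$\beta\in\GL\cdot\alpha$.
\item[(iii)] $\mathcal F(L_\alpha)=\{t>0:t\Lambda_\alpha=\Lambda_\alpha\}$. This group is infinite
cyclic if $\alpha$ is quadratic, and trivial otherwise.
\item[(iv)] $\mathrm{Out}(L_\alpha)\cong\mathrm{Hom}(\SL,\T)\cong\Z/12\Z$.
\end{itemize}
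\end{corollary}
\begin{proof}
Since $\SL$ is normal in $\GL$, the matrix $h$ imposes no condition. Also $|c\alpha+d|=1$
holds only for $c=0$. This gives (i), (ii) and the formula in (iii). The ring
$\{t\in\R:t\Lambda_\alpha\subseteq\Lambda_\alpha\}$ is an order in $\mathbb Q(\alpha)$ if $\alpha$
is quadratic, and it is $\Z$ otherwise. So (iii) follows from Dirichlet's unit theorem.

For (iv), let $\Phi\in\mathrm{Aut}(L_\alpha)$. Apply Proposition \ref{prop:reduce} and Theorem
\ref{thm:arith} to $L^2(L_\alpha)$ with the right action twisted by $\Phi$. Here $t=1$ and
$\beta=\alpha$, so $\det h=1$. We obtain a unit vector $\xi\in L^2(L_\alpha)$ and scalars
$\chi(x)$ with $\xi\Phi(W_x)=\chi(x)W_{hx}\xi$. Then $\chi$ is a character of $\Z^2$, and $\xi$ is
a unitary because $R_\alpha'\cap L_\alpha=\C1$. After an inner perturbation we may thus assume
that $\Phi|_{R_\alpha}=\gamma_z$ for some $z$.

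The unitary $\Phi(u_g)$ normalizes $R_\alpha$ and induces $\gamma_{z-gz}\sigma_g$ on it. Every
normalizing unitary lies in some $R_\alpha u_{g_1}$. So Lemma \ref{lem:outer} gives
$z-gz\in\Lambda_\alpha^2$ for all $g$. Taking the two elementary matrices for $g$, we find
$z\in\Lambda_\alpha^2$. After a further inner perturbation $\Phi$ is the identity on $R_\alpha$,
and then it multiplies the $u_g$ by a character of $\SL$. Such an automorphism is inner only
for the trivial character, again because $R_\alpha'\cap L_\alpha=\C1$.
\end{proof}

\section{The HNN Extensions of Non-commutative Tori}

\subsection{Setting}
Put $D_\alpha:=\langle u_\alpha\rangle''$ and $C_\alpha:=\langle v_\alpha\rangle''$. These are
orthogonal Cartan subalgebras of $R_\alpha$. Following \cite[\S6.1]{Ue}, let $M_\alpha$ be the
HNN extension of $R_\alpha$ along the isomorphism $D_\alpha\to C_\alpha$,
$u_\alpha\mapsto v_\alpha$, with respect to the trace preserving expectations. It is a type
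II$_1$ factor generated by $R_\alpha$ and a stable unitary $s$ with $sv_\alpha s^*=u_\alpha$.

Let $G:=\langle a,s:[a,s^{-1}as]=1\rangle$, and put $a_j:=s^{-j}as^j$ and
\[
A:=\langle a_0\rangle\subseteq K:=\langle a_0,a_1\rangle\subseteq H:=\langle a_{-1},a_0,a_1\rangle.
\]
Then $G$ is the HNN extension of $K\cong\Z^2$ along $a_0\mapsto a_1$. By the normal form
theorem and \cite[Theorem 3.3]{Ue}, the words in $u_\alpha$ and $s$ give an orthonormal basis of
unitaries $(w_g)_{g\in G}$ of $M_\alpha$ with $w_gw_{g'}\in\T w_{gg'}$. For a subgroup $S$ of
$G$, let $M_\alpha[S]$ be the von Neumann algebra spanned by the $w_g$, $g\in S$. Then
$M_\alpha[A]=D_\alpha$ and $M_\alpha[K]=R_\alpha$. We put $P_\alpha:=M_\alpha[H]$. The subalgebra
$D_\alpha$ is regular in $P_\alpha$.

\subsection{Control of Intertwiners}

\begin{lemma}\label{lem:tree}
We have $H=\langle a_{-1},a_0\rangle*_A\langle a_0,a_1\rangle\cong\Z\times\mathbb F_2$. Moreover,
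the following hold.
\begin{itemize}
\item[(i)] If $g\notin H$, then $A\cap gAg^{-1}$ is trivial.
\item[(ii)] If $g\notin H$, then $H\cap gHg^{-1}$ lies in a conjugate of $K$.
\item[(iii)] The groups $K\cap gKg^{-1}$ for $g\notin K$, and $K\cap gAg^{-1}$ for $g\in G$, each
lie in $\langle a_0\rangle$ or in $\langle a_1\rangle$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider the Bass--Serre tree \cite{Se} with vertex set $G/K$ and edge set $G/A$. The edge
$A$ joins the vertices $K$ and $sK$. An edge at the vertex $K$ has stabilizer
$\langle a_0\rangle$ or $\langle a_1\rangle$, and those with stabilizer $\langle a_0\rangle$ form
one $K$-orbit. The situation at $sK$ is the same. This gives (iii).

The group $H$ is generated by the stabilizers of the two ends of the edge $A$. So the edges
$hA$, $h\in H$, form a subtree $T$, and the action of $H$ on $T$ gives the stated splitting.
Let $j\neq0$. The fixed set of $a_0^j$ is a subtree containing $T$. By the description of the
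edge stabilizers, an edge that is fixed by $a_0^j$ and meets $T$ belongs to $T$. Hence the
fixed set is $T$, and (i) follows. If $g\notin H$, then $T$ and $gT$ have no common edge. So
$H\cap gHg^{-1}$ fixes the vertex of $T$ nearest to $gT$, which proves (ii).
\end{proof}

The next lemma is a standard variant of \cite[Theorem 1.1]{IPP}. We write $M$ for $M_\alpha$.

\begin{lemma}\label{lem:control}
Let $S,T$ be subgroups of $G$. Let $\phi_1:B\to M[S]^{(n)}$ and $\phi_2:B\to M[T]^{(m)}$ be
normal $*$-homomorphisms. Let $x\in\phi_1(1)\left(M_{n,m}(\C)\otimes M\right)$ satisfy
$\phi_1(b)x=x\phi_2(b)$ for all $b\in B$. If $x$ has a non-zero Fourier component on the
double coset $SgT$, then $\phi_1(B)\preceq_{M[S]}M[S\cap gTg^{-1}]$.
\end{lemma}
\begin{proof}
The component $x_0$ of $x$ on $SgT$ satisfies the same relations as $x$. Put
$E:=E_{M[S\cap gTg^{-1}]}$. If the conclusion fails, there are unitaries $b_j\in B$ with
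$\|E(y^*\phi_1(b_j)y')\|_2\to0$ for all $y,y'\in M[S]^{(n)}$. Let $\eta=yw_gz$ and
$\eta'=y'w_gz'$, where $z,z'$ are $n\times m$ matrices over $M[T]$. Then
\[
E_{M[T]}(\eta^*\phi_1(b_j)\eta')=z^*w_g^*E(y^*\phi_1(b_j)y')w_gz',
\]
so $\langle\phi_1(b_j)\eta',\eta\phi_2(b_j)\rangle\to0$. By density this also holds for
$\eta=\eta'=x_0$. In that case the inner product equals $\|x_0\|_2^2$, so $x_0=0$.
\end{proof}

The two lemmas show that $R_\alpha'\cap M_\alpha=\C1$ and $D_\alpha'\cap M_\alpha\subseteq P_\alpha$.
In particular $P_\alpha$ is a factor. It is non-amenable, because it contains
$M_\alpha[\langle a_{-1},a_1\rangle]\cong L(\mathbb F_2)$.

\subsection{Position of the Base Algebra}
We use the following theorem of Vaes \cite[Theorem 4.1]{Va}. Let $M$ be a tracial HNN
extension of $N$ along $D$, let $B\subseteq pMp$ be amenable relative to $N$, and let
$\widetilde B$ be the algebra generated by the normalizer of $B$ in $pMp$. Then
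$B\preceq_MD$, or $\widetilde B\preceq_MN$, or $\widetilde B$ is amenable relative to $D$.

\begin{proposition}\label{prop:base}
Suppose that $M_\beta\cong M_\alpha^t$. Then there is an isomorphism
$\theta:R_\beta\to pR_\alpha^{(n)}p$ such that $\cH(\theta)$ has left dimension $t$ and, inside
$R_\alpha$,
\[
\theta(D_\beta)\preceq D_\alpha,\ \ \theta(C_\beta)\preceq C_\alpha\qquad\text{or}\qquad
\theta(D_\beta)\preceq C_\alpha,\ \ \theta(C_\beta)\preceq D_\alpha.
\]
\end{proposition}
\begin{proof}
Let $\Phi:M_\beta\to pM_\alpha^{(n)}p$ be an isomorphism onto the $t$-amplification. We are free
to replace $\Phi$ by $w^*\Phi(\,\cdot\,)w$, where $w$ is a rectangular matrix over $M_\alpha$
with $ww^*=p$. We call this conjugating $\Phi$.

The normalizer of $\Phi(D_\beta)$ generates an algebra containing the non-amenable irreducible
subfactor $\Phi(P_\beta)$. That algebra is therefore a non-amenable factor. Since $R_\alpha$ is
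amenable, Vaes' theorem applied to $M_\alpha^{(n)}$ gives
\begin{equation}\label{eq:DD}
\Phi(D_\beta)\preceq_{M_\alpha}D_\alpha.
\end{equation}

\emph{We may assume that $\Phi(P_\beta)\subseteq pP_\alpha^{(n)}p$.} Take
$\phi:D_\beta\to D_\alpha^{(m)}$ and a partial isometry $w$ with $\Phi(d)w=w\phi(d)$, as in Facts
\ref{facts:popa} (A). If a unitary $y\in P_\beta$ normalizes $D_\beta$, then $w^*\Phi(y)w$
intertwines $\phi$ and $\phi\circ\Ad y^*$. Since $D_\beta$ is diffuse, Lemmas \ref{lem:tree} (i)
and \ref{lem:control} show that $w^*\Phi(y)w\in P_\alpha^{(m)}$. Hence
$w^*\Phi(P_\beta)w\subseteq P_\alpha^{(m)}$. Moreover
$ww^*\in\Phi(D_\beta'\cap M_\beta)\subseteq\Phi(P_\beta)$. Choose partial isometries
$y_1,\dots,y_j$ in the factor $\Phi(P_\beta)$ with $y_i^*y_i\le ww^*$ and $\sum_iy_iy_i^*=p$.
Conjugating $\Phi$ by the row $[y_1w,\dots,y_jw]$ gives the assertion.

\emph{We may assume instead that $\Phi(R_\beta)\subseteq pR_\alpha^{(n)}p$.} Both $R_\beta$ and
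$sR_\beta s^*$ lie in $P_\beta$. So $\Phi(s^*)$ intertwines two homomorphisms of $R_\beta$ into
$P_\alpha^{(n)}$, the first of which is $\Phi$. Since $\Phi$ is onto, $\Phi(s^*)$ does not belong to
$P_\alpha^{(n)}$. Lemmas \ref{lem:tree} (ii) and \ref{lem:control} now give
$\Phi(R_\beta)\preceq_{M_\alpha}R_\alpha$. Take new $\phi:R_\beta\to R_\alpha^{(m)}$ and $w$ with
$\Phi(y)w=w\phi(y)$. Then $ww^*=p$, because $R_\beta'\cap M_\beta=\C1$. A type II$_1$ factor does
not intertwine into an abelian algebra, so $w^*w\in R_\alpha^{(m)}$ by Lemmas \ref{lem:tree} (iii)
and \ref{lem:control}. Conjugating $\Phi$ by $w$ gives the assertion.

\emph{This inclusion is an equality.} Apply what we have proved to an amplification of
$\Phi^{-1}$. We get a row $w'$ over $M_\beta$ with $w'w'^*=1$ and
$w'^*\Phi^{-1}(pR_\alpha^{(n)}p)w'\subseteq R_\beta^{(m')}$. For $y\in R_\beta$ we have
$yw'=w'(w'^*yw')$. So the entries of $w'$ lie in $R_\beta$, by the same two lemmas. Hence
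$\Phi^{-1}(pR_\alpha^{(n)}p)\subseteq R_\beta$.

Put $\theta:=\Phi|_{R_\beta}$. The relation \eqref{eq:DD} is unaffected by conjugation. It also
holds for $\Phi(C_\beta)$, since $C_\beta=s^*D_\beta s$. By Lemmas \ref{lem:tree} (iii) and
\ref{lem:control}, each of $\theta(D_\beta)$ and $\theta(C_\beta)$ intertwines into $D_\alpha$ or
$C_\alpha$ inside $R_\alpha$. If both intertwined into the same one, Facts \ref{facts:popa} (B)
would make $D_\beta$ and $C_\beta$ inner conjugate in $R_\beta$. This is impossible, because
$\|E_{C_\beta}(y^*u_\beta^jy')\|_2\to0$ as $j\to\infty$ for all $y,y'\in R_\beta$.
\end{proof}

\subsection{Classification}

\begin{proposition}\label{prop:masa}
An isomorphism $\theta$ as in Proposition \ref{prop:base} satisfies {\rm(U)}.
\end{proposition}
\begin{proof}
Put $Q:=R_\alpha^{(n)}$, $B_1:=\theta(D_\beta)$ and $B_2:=\theta(C_\beta)$. By Facts
\ref{facts:popa} (B), there are partial isometries $w_1,w_2\in Q$ such that $w_i^*B_iw_i$ is a
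corner of $\C^n\otimes D_i$, where $\{D_1,D_2\}=\{D_\alpha,C_\alpha\}$. Every $\gamma_z$ preserves
$D_1$ and $D_2$. Let $m_i$ be the coordinate axis consisting of those $z$ that fix $D_i$
pointwise. Then $\R^2=m_1+m_2$.

Let $z_k\to0$, and let $\psi:=(\gamma_{z_k})$ act on $Q^\omega$. It suffices to prove that
$\psi(b_1b_2)\in\T\,b_1b_2$ for all elements of the form $b_1=(\theta(u_\beta^{j_k}))$ and
$b_2=(\theta(v_\beta^{l_k}))$. Writing $z_k$ as a sum and using symmetry, we may assume that
$z_k\in m_2$ for all $k$.

The automorphism $\psi$ fixes $w_1$ and $w_2$. So it preserves $B_1^\omega$, and it fixes
$B_2^\omega$ pointwise. Hence $c:=b_1^*\psi(b_1)$ lies in $B_1^\omega$. Each $b_2$ commutes with
$b_1$ up to a scalar, and with $\psi(b_1)$ up to the same scalar. So $c$ commutes with $b_2$,
for every choice of the sequence $(l_k)$. In terms of a representing sequence this says that
\[
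\lim_{k\to\omega}\ \sup_{l\in\Z}\|[c_k,\theta(v_\beta^l)]\|_2=0.
\]
Since $B_2$ is maximal abelian in $pQp$, averaging over $l$ gives $c\in B_2^\omega$. But $B_1$ and
$B_2$ are orthogonal, so $B_1^\omega\cap B_2^\omega=\C p$. Thus $c$ is a scalar, as required.
\end{proof}

We can now answer Ueda's question.

\begin{theorem}\label{thm:hnn}
Let $\alpha,\beta$ be irrational. Then $M_\alpha\cong M_\beta$ if and only if
$\beta\equiv\pm\alpha$ mod $\Z$. More generally, $M_\beta\cong M_\alpha^t$ implies
$t\Lambda_\beta=\Lambda_\alpha$. In particular, $\mathcal F(M_\alpha)$ is trivial unless $\alpha$ is
quadratic.
\end{theorem}
\begin{proof}
Suppose that $M_\beta\cong M_\alpha^t$. By Propositions \ref{prop:base}, \ref{prop:masa} and
\ref{prop:linear}, there is a linear equivalence $R_\alpha$-$R_\beta$ bimodule of left dimension
$t$. So $t\Lambda_\beta=\Lambda_\alpha$ by Theorem \ref{thm:arith}. For $t=1$ this means that
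$\beta\equiv\pm\alpha$ mod $\Z$.

Conversely, $M_\alpha$ depends only on the class of $\alpha$ mod $\Z$. The isomorphism
$R_{-\alpha}\to R_\alpha$ given by $u_{-\alpha}\mapsto v_\alpha$ and $v_{-\alpha}\mapsto u_\alpha$
exchanges the two Cartan subalgebras. By \cite[Theorem 3.3]{Ue} it extends to an isomorphism
$M_{-\alpha}\to M_\alpha$ that sends $s$ to $s^*$.
\end{proof}

\subsection{Remark and Question}
For the factors $M_\alpha$ we have proved the converse implication only for $t=1$. The
Heisenberg bimodule does not supply it directly for other $t$. The reason is that $D_\alpha$ is
not a factor, so a corner of $M_\alpha$ is not simply the HNN extension of the corresponding
corner of $R_\alpha$. We do not know whether $M_\alpha$ and $M_{1/\alpha}$ are stably isomorphic,
or whether $\mathcal F(M_\alpha)$ is non-trivial for quadratic $\alpha$.

\end{document}
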